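\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumitem,esint,slashed,hyperref}

\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\scal}{\mathrm{scal}}
\newcommand{\dvol}{\,\mathrm{dvol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbR}{\mathbb R}
\newcommand{\calE}{\mathcal E}

\title{Harmonic weights and total mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fill-ins, scalar curvature, total mean curvature, Jang equation, positive energy theorem}

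\begin{document}

\begin{abstract}
We bound the total mean curvature of an arbitrary fill-in of a closed Riemannian $n$-manifold, $n\ge2$, in terms of a lower scalar curvature bound and the $L^{2n/(n+1)}$-norm of the negative part of the mean curvature. No spin structure is needed and the dimension is unrestricted. In particular, Gromov's conjecture holds under any pointwise lower bound on the mean curvature. For every boundary metric, the exponent $2n/(n+1)$ and the leading coefficient of the scalar curvature term are optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a closed Riemannian manifold $(M,g_M)$ of dimension $n$, not necessarily connected. Its \emph{fill-ins} are the compact Riemannian manifolds $(\Omega,g)$ with boundary $(M,g_M)$. We denote by $H$ the mean curvature of $M$ for the exterior normal, so that $H=n$ for the unit ball in $\bbR^{n+1}$.

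\begin{conjecture}[Gromov {\cite[p.~232]{G}}]
For each $\sigma\in\bbR$, the integral $\int_MH$ is bounded above on the class of fill-ins of $(M,g_M)$ with $\scal_g\ge\sigma$.
\end{conjecture}

In this generality the conjecture fails for $n\ge2$, as shown by B\"ar \cite{Ba2} and, for every boundary metric, by Z.~Wang \cite{Wa}. Some control of the negative part $H_-=\max\{-H,0\}$ is therefore necessary. We determine how much is needed on the scale of Lebesgue spaces. Write $\fint_M$ for the mean value, and put
\[
\|f\|_q=\Big(\fint_M|f|^q\Big)^{1/q},\qquad p=\frac{2n}{n+1}.
\]

\begin{maintheorem}
Let $(M,g_M)$ be a closed Riemannian manifold of dimension $n\ge2$ which bounds a compact manifold.
\begin{enumerate}[label=\textbf{(\Alph*)},leftmargin=*]
\item There is a constant $C=C(M,g_M)$ such that, for every $c\ge0$, every fill-in with $\scal_g\ge-\frac{n+1}{n}c^2$ satisfies
\[
\fint_M\max\{H,-c\}\ \le\ c+2\,\big\|(H+c)_-\big\|_p+C .
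\]
\item For every $1\le q<p$ there is a sequence of fill-ins with $\scal_g>0$ along which $\|H_-\|_q\to0$ and $\int_MH\to\infty$.
\item For every $\eps>0$ and all sufficiently large $c$ there is a fill-in with $\scal_g\ge-\frac{n+1}{n}c^2$ and $H\ge(1-\eps)c$.
\end{enumerate}
\end{maintheorem}

Two special cases of (A) are worth recording. If $\scal_g\ge\sigma$ with $\sigma\le0$, then
\begin{align}
\fint_MH&\le\sqrt{\tfrac{n}{n+1}|\sigma|}+2\|H_-\|_p+C,\label{eq:Lp}\\
\fint_MH&\le\max\Big\{\sqrt{\tfrac{n}{n+1}|\sigma|},\,|\kappa|\Big\}+C\qquad\text{if } H\ge\kappa,\ \kappa\le0.\label{eq:pointwise}
\end{align}
By (B), no function of $\sigma$ and $\|H_-\|_q$ bounds $\int_MH$ when $q<p$. By (C), the coefficient of $c$ cannot be lowered. We do not know the best constant in place of the factor $2$, and $C$ is not explicit.

\medskip

Earlier upper bounds for sign-changing $H$ assume that $H\ge\kappa$ pointwise and that $\Omega$ is spin. Such bounds were obtained independently by Frenck--Hanke--Hirsch \cite{FHH} and by B\"ar \cite{Ba1}, who found the coefficient $\sqrt{n/(n+1)}$. A sharp spinorial version appears in \cite{T}. For non-spin fill-ins, the work of Shi--Tam \cite{ST}, Mantoulidis--Miao \cite{MM} and Shi--Wang--Wei \cite{SWW} was extended in \cite{FHH} to $\kappa>0$, and to $\kappa=0$ when $M$ is spin. Wang--Wei \cite{WW} removed the spin condition for $\kappa=0$. The restriction $n\le6$ in \cite{FHH} disappears with the hyperboloidal positive mass theorem of \cite{HKLZ}.

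Inequality \eqref{eq:pointwise} settles the remaining case, that of non-spin fill-ins with $\kappa<0$, which is raised in \cite[Section~3]{FHH}. To our knowledge, \eqref{eq:Lp} is new even for spin fill-ins of the round $2$-sphere.

\begin{convention}
Components of a fill-in without boundary are discarded. We write $\Delta=\dv\nabla$, and $\gamma_\circ$ is the unit round metric on $S^n$. An error term $O_\infty(|x|^{-a})$ is one whose $j$-th derivatives are $O(|x|^{-a-j})$ for all $j\ge0$.
\end{convention}

\subsection{Proof outline}

As in \cite{FHH}, we regard a fill-in as an initial data set with $k$ a multiple of $g$. A constant multiple compensates for a pointwise lower bound on $H$. We let the multiple grow like a power of a harmonic function $z$, and we pay for its gradient with a weight built from the same function. A nonlinear boundary condition for $z$ makes the outer null expansion $\theta_+$ positive. The vanishing of the total flux of $z$ then bounds the cost by $\|H_-\|_p$ (Section~\ref{sec:harmonic}).

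It remains to bound the integral of the other expansion $\theta_-$. For $n=2$ this is done with spinors, following B\"ar (Section~\ref{sec:spin}). For $n\ge3$ it follows from Theorem~\ref{thm:boundary} below, whose proof occupies Sections~\ref{sec:gluing}--\ref{sec:null}. Parts (B) and (C) are proved in Appendix~\ref{app}.

The exponent $p$ comes from Schwarzschild metrics of very negative mass, in which $\int|H|^p$ is almost the same on all centred spheres in a fixed annulus. For $n=2$ the same exponent occurs in the mass of a zero area singularity of Bray--Jauregui \cite{BJ}. Harmonic functions have been used to handle boundary mean curvature in positive mass theorems before, for instance by Hirsch--Miao \cite{HM}.

\subsection{Weighted data sets}

The weight has to be switched off at the boundary without changing the boundary metric. We therefore encode it by a vector field which need not be a gradient.

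\begin{definition}
A \emph{weighted data set} is a Riemannian $(n+1)$-manifold $(N,g)$ with a symmetric $2$-tensor $k$, a vector field $X$ and a function $\psi$. We put
\begin{align*}
\mu&=\tfrac12\big(\scal_g+(\tr k+\psi)^2-|k|^2-\psi^2\big)-\dv X-\tfrac12|X|^2,\\
J&=\dv k-d(\tr k+\psi)+k(X,\cdot),\\
\calE(v)&=\mu+J(v)+\tfrac{1}{2(n+1)}\langle X,v\rangle^2 .
\end{align*}
The data set is \emph{admissible} if $\calE(v)>0$ for all $v\in TN$ with $|v|\le1$. For a hypersurface $\Sigma$ with unit normal $\nu$ and mean curvature $H$ we put
\[
P=\tr_\Sigma k+\psi,\qquad\theta_\pm=H+\langle X,\nu\rangle\pm P,\qquad\beta=k(\nu,\cdot)|_{T\Sigma}.
\]
A pair of functions $(\theta_+,\theta_-)$ on a closed Riemannian manifold $(\Sigma,\gamma)$ is \emph{fillable} if it arises, for the exterior normal and with $\beta=0$, from a compact admissible weighted data set with boundary $(\Sigma,\gamma)$.
\end{definition}

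The inequality $\mu>|J|$ implies admissibility. For $X=0$ and $\psi=0$, admissibility is the strict dominant energy condition. For $k=0$ and $\psi=0$, it says that $\scal_g-2\dv X-|X|^2>0$.

\begin{theorem}\label{thm:boundary}
For every closed Riemannian manifold $(M,g_M)$ of dimension $n\ge3$ there is a constant $C$ such that $\int_M\theta_-\le C$ for every fillable pair with $\theta_+\ge1$.
\end{theorem}

The one deep input is the spacetime positive energy theorem, stated as Theorem~\ref{thm:PET}. For $n\le6$ Eichmair's theorem \cite{E} suffices. For $n\ge7$ we rely on the preprint \cite{BW} of Brendle--Wang.

\section{Fill-ins without a lower mean curvature bound}\label{sec:harmonic}

Let $(\Omega,g)$ be a fill-in with $\scal_g\ge-\frac{n+1}nc^2$. Put
\[
a=c+1,\qquad s=\frac{n+1}{n-1},\qquad\text{so that}\quad p=1+\frac1s .
\]
Choose $e\in C^\infty(M)$ with $(H+c)_-\le e\le(H+c)_-+1$.

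\begin{lemma}\label{lem:z}
There is a smooth harmonic function $z\ge1$ on $\Omega$ such that $W:=\frac an(z^s-1)$ satisfies
\begin{equation}\label{eq:bc}
s\,\partial_\nu z=z\,(e-W)\quad\text{on }M .
\end{equation}
Moreover, $\fint_MW\le\|e\|_p$.
\end{lemma}

\begin{proof}
The constant $1$ is a subsolution of this boundary value problem, and every large constant is a supersolution. Monotone iteration and elliptic regularity give a smooth solution between them.

Put $\zeta=W+\frac an=\frac anz^s$. Since $\int_M\partial_\nu z=0$, equation \eqref{eq:bc} gives $\int_Mz\zeta=\int_Mz(e+\frac an)$. As $z$ is a constant multiple of $\zeta^{p-1}$, H\"older's inequality yields
\[
\|\zeta\|_p^p=\fint_M\zeta^{p-1}\big(e+\tfrac an\big)\le\|\zeta\|_p^{p-1}\big(\|e\|_p+\tfrac an\big).
\]
Hence $\fint_M\zeta\le\|\zeta\|_p\le\|e\|_p+\frac an$.
\end{proof}

We define
\begin{equation}\label{eq:data}
X=s\,\nabla\log z,\qquad k=\Big(\frac an+\frac{W}{n-1}\Big)g,\qquad\psi=-\frac W{n-1}.
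\end{equation}
Since $z$ is harmonic,
\begin{equation}\label{eq:ids}
-\dv X=\frac{n-1}{n+1}|X|^2,\qquad\nabla W=\Big(W+\frac an\Big)X .
\end{equation}
Along $M$ we have $\beta=0$, $P=a+W$ and $\langle X,\nu\rangle=e-W$. Therefore
\begin{equation}\label{eq:thetas}
\theta_+=H+e+a\ge1,\qquad\theta_-=H+e-a-2W .
\end{equation}

\begin{lemma}\label{lem:adm}
For $n\ge3$ the weighted data set \eqref{eq:data} is admissible.
\end{lemma}

\begin{proof}
Let $|v|\le1$ and $x=\langle X,v\rangle$. Using $W\ge0$ and \eqref{eq:ids}, we find
\begin{align*}
(\tr k+\psi)^2-|k|^2-\psi^2&=(n+1)\Big(\frac an+\frac W{n-1}\Big)\Big(a+\frac{n-2}{n-1}W\Big)\\
&\ge\frac{n+1}na^2+\frac{(n+1)(n-2)}{(n-1)^2}W^2,\\
-2\dv X-|X|^2&=\frac{n-3}{n+1}|X|^2\ge\frac{n-3}{n+1}x^2,\\
J(v)&=-dW(v)+k(X,v)=-\frac{n-2}{n-1}Wx .
\end{align*}
It follows that
\[
2\calE(v)\ge\scal_g+\frac{n+1}na^2+\frac{n-2}{n+1}\Big(x-\frac{n+1}{n-1}W\Big)^2>0.\qedhere
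\]
\end{proof}

\begin{proof}[Proof of (A)]
There is a constant $C'=C'(M,g_M)$ with $\fint_M\theta_-\le C'$. For $n\ge3$ this follows from \eqref{eq:thetas}, Lemma~\ref{lem:adm} and Theorem~\ref{thm:boundary}. For $n=2$ it is Proposition~\ref{prop:spin} below. Since $\max\{H,-c\}\le H+e$, Lemma~\ref{lem:z} gives
\[
\fint_M\max\{H,-c\}\le a+2\|e\|_p+C'\le c+2\|(H+c)_-\|_p+C'+3.\qedhere
\]
\end{proof}

\section{Spin fill-ins}\label{sec:spin}

Here we combine the argument of \cite{Ba1} with the conformal covariance of the Dirac operator. The proof works for spin fill-ins of any dimension, but we need it only for $n=2$.

\begin{proposition}\label{prop:spin}
Suppose that $n=2$. Then the function $\theta_-$ in \eqref{eq:thetas} satisfies $\int_M\theta_-\le C(M,g_M)$.
\end{proposition}

\begin{proof}
We pass to the orientation cover of $\Omega$. It is an orientable $3$-manifold, hence spin. Its boundary is the orientation cover of $M$, which has finitely many orientations and spin structures. We may thus assume that $\Omega$ is spin and induces a fixed spin structure on $M$.

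Put $\varrho=z^{s/n}$, $g'=\varrho^2g$, $V=(a+W)/\varrho$ and
\[
Q=\scal_{g'}+\tfrac{n+1}nV^2-2|dV|_{g'} .
\]
The conformal transformation formulas and \eqref{eq:ids} give
\begin{align*}
\varrho^2Q&=\scal_g-2\dv X-\tfrac{n-1}n|X|^2+\tfrac{n+1}n(a+W)^2-2\big|\nabla W-\tfrac1n(a+W)X\big|\\
&=\scal_g+\tfrac{n+1}n(a^2+2aW)+\tfrac{1}{n(n+1)}\big((n-1)|X|-(n+1)W\big)^2>0 .
\end{align*}
The mean curvature $H'$ of $M$ for $g'$ satisfies $H'\pm V=\theta_\pm/\varrho$.

Along $M$ the spinor bundle splits as $S^+\oplus S^-$, according to the eigenvalues $\pm1$ of $i$ times Clifford multiplication by the interior normal. The boundary Dirac operator interchanges the two summands. We denote it by $D'$ for $g'$ and by $D$ for $g$. Suppose that $\slashed D_{g'}\Phi=i\frac{n+1}{2n}V\Phi$. The Weitzenb\"ock formula for the connection $\nabla_Y+\frac{i}{2n}V\,Y\cdot$ gives
\begin{equation}\label{eq:witten}
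\frac12\int_\Omega Q|\Phi|^2+\int_M\big((H'-V)|\Phi^+|^2+(H'+V)|\Phi^-|^2\big)\le4\,\mathrm{Re}\int_M\langle D'\Phi^+,\Phi^-\rangle ,
\end{equation}
with all integrals taken for $g'$. This is the computation in \cite[Section~4]{Ba1}. The only change is the additional interior term $-\frac12\langle i\,\nabla V\cdot\Phi,\Phi\rangle$, which is accounted for in $Q/4$.

Since $Q>0$ and $H'+V>0$, a solution with $\Phi^+=0$ vanishes. The adjoint problem has $-V$ in place of $V$ and the boundary condition $\Phi^-=0$. By the same inequality it has no nonzero solution either. Both problems are elliptic \cite{BB}, so $\Phi^+$ can be prescribed arbitrarily.

Put $\Psi=\varrho^{(n-1)/2}\Phi|_M$. Since $D'=\varrho^{-(n+1)/2}D\varrho^{(n-1)/2}$, inequality \eqref{eq:witten} implies, with integrals now taken for $g_M$,
\[
\int_M\theta_-|\Psi^+|^2\le\int_M\big(4|D\Psi^+||\Psi^-|-\theta_+|\Psi^-|^2\big)\le4\int_M|D\Psi^+|^2 .
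\]
Fix finitely many sections $\xi_j$ of $S^+$ with $\sum_j|\xi_j|^2=1$. Prescribing $\Psi^+=\xi_j$ and summing over $j$ gives the claim.
\end{proof}

\section{Gluing along creases}\label{sec:gluing}

Consider a weighted data set on $\Sigma\times I$ with $g=dt^2+\gamma_t$. Put $A=\frac12\partial_t\gamma_t$, $K=k|_{T\Sigma}$ and $\lambda=k(\partial_t,\partial_t)$. Inserting $\scal_g=\scal_{\gamma_t}-2\partial_tH-H^2-|A|^2$ into the definitions gives
\begin{equation}\label{eq:constraints}
\mu\pm J(\partial_t)=-\partial_t\theta_\pm\pm\lambda\theta_\pm+R_\pm,\qquad J|_{T\Sigma}=\partial_t\beta-d\lambda+R_0 .
\end{equation}
The remainders $R_\pm$ and $R_0$ depend only on $\gamma_t,A,K,\beta,X,\psi$ and their derivatives along $\Sigma$. If $X$, $\psi$ and $\beta$ vanish, then
\begin{equation}\label{eq:remainders}
R_\pm=\tfrac12\big(\scal_{\gamma_t}-|A\pm K|^2-\theta_+\theta_-\big),\qquad R_0=\dv_{\gamma_t}K-dP .
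\end{equation}
The inequality $\mu>|J|$ holds if and only if the triple $(\mu+J(\partial_t),\,\mu-J(\partial_t),\,J|_{T\Sigma})$ lies in the open cone
\[
\mathcal C=\{(x_+,x_-,\omega): x_+>0,\ x_+x_->|\omega|^2\}.
\]

Condition \eqref{eq:crease} below is the strict form of the crease condition of Kazaras--Khuri--Lin \cite{KKL}, with the weight included in $\theta_\pm$. Related smoothing results are in \cite{Mi1,BH,JW}.

\begin{lemma}\label{lem:glue}
Let $N_0$ and $N_1$ be admissible weighted data sets whose boundaries contain a common closed Riemannian manifold $(\Sigma,\gamma)$ as a union of components. Compute $\theta_\pm^j$ and $\beta^j$ for the normal pointing from $N_0$ to $N_1$. Suppose that, for some $b\in C^\infty(\Sigma)$,
\begin{equation}\label{eq:crease}
(\Delta_+,\Delta_-,\omega):=\big(e^{b}\theta^0_+-\theta^1_+,\ e^{-b}\theta^0_--\theta^1_-,\ \beta^1-\beta^0-db\big)\in\mathcal C .
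\end{equation}
Then $N_0\cup_\Sigma N_1$ carries admissible data which agree with the given ones outside an arbitrarily small neighbourhood of $\Sigma$. If $b=0$ and $k$, $\psi$ vanish on both pieces, then $k$, $\psi$ vanish for the glued data, and so does $X$ if it vanishes on both pieces.
\end{lemma}

\begin{proof}
We insert a layer $\Sigma\times[0,\delta]$ and write $\tau=t/\delta$. Fix a smooth function $\zeta$ on $[0,1]$ which equals $0$ near $0$ and $1$ near $1$. Set
\begin{align*}
\theta_\pm(\tau)&=e^{\pm\zeta b}\big(\theta^0_\pm-\tau e^{\mp b}\Delta_\pm\big),\\
\beta(\tau)&=\beta^0+\zeta\,db+\tau\omega,\\
\lambda(\tau)&=(1-\tau)\lambda^0+\tau\lambda^1+\delta^{-1}\zeta'b .
\end{align*}
These agree with the given values at $\tau=0$ and $\tau=1$. Interpolate $X$, $\psi$, $A$ and $K$ linearly in $\tau$. Then add multiples of $\gamma$ to $A$ and $K$ so that the expansions, with traces taken for $\gamma$, equal $\theta_\pm(\tau)$. These corrections vanish at both ends. Finally put $\gamma_t=\gamma+2\int_0^tA$.

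We have $\gamma_t=\gamma+O(\delta)$ in $C^\infty(\Sigma)$ and $\partial_t\gamma_t=O(1)$. By \eqref{eq:constraints},
\[
\big(\mu+J(\partial_t),\,\mu-J(\partial_t),\,J|_{T\Sigma}\big)=\delta^{-1}\big(e^{(\zeta-1)b}\Delta_+,\,e^{-(\zeta-1)b}\Delta_-,\,\omega\big)+O(1).
\]
So the closed layer is admissible for small $\delta$.

In a collar of $N_1$, add $\chi\cdot(\gamma_\delta-\gamma)$ to the metric, where $\chi$ is a fixed cutoff function of the distance to $\Sigma$ that equals $1$ near $\Sigma$. This change is $O(\delta)$ in $C^\infty$, so it preserves admissibility.

The three pieces now form a piecewise smooth data set in which $g$ is $C^{1,1}$ and $k,X,\psi$ are Lipschitz. Near the layer, $\calE$ has a positive lower bound on each piece. The expression $\calE(v)$ is affine in $\partial^2g,\partial k,\partial X,\partial\psi$, with coefficients that depend continuously on $v,g,\partial g,k,X,\psi$. Mollify in $t$ near the layer, at a sufficiently small scale, and return to the unmollified data by a fixed cutoff where they are smooth. This gives smooth admissible data. The last assertion is clear from the construction.
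\end{proof}

Given smooth functions $\theta'_\pm$ and $\Lambda$ on $(\Sigma,\gamma)$, consider the following data near $\Sigma\times\{0\}\subset\Sigma\times\bbR$:
\begin{equation}\label{eq:germ}
g=dt^2+\Big(1+\frac{\theta'_++\theta'_-}{n}\,t-\Lambda t^2\Big)\gamma,\quad k=\frac{\theta'_+-\theta'_-}{2n}\,g,\quad X=0,\quad\psi=0 .
\end{equation}
At $t=0$ the expansions are $\theta'_\pm$ and $\beta=0$. There $\mu-n\Lambda$ and $J$ do not depend on $\Lambda$. Thus \eqref{eq:germ} is admissible along $t=0$ if $\Lambda$ is large.

\begin{corollary}\label{cor:lower}
Let $(\theta_+,\theta_-)$ be fillable, and suppose that
\[
(e^b\theta_+-\theta'_+,\ e^{-b}\theta_--\theta'_-,\ db)\in\mathcal C
\]
for some $b\in C^\infty(\Sigma)$. Then $(\theta'_+,\theta'_-)$ is fillable. For any $\Lambda$ that makes \eqref{eq:germ} admissible along $t=0$, the filling can be chosen to agree with \eqref{eq:germ} near its boundary.
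\end{corollary}

\begin{proof}
For small $\delta$ the data \eqref{eq:germ} are admissible on $\Sigma\times[-\delta,0]$. A $C^\infty$-small change of the given filling makes its boundary metric equal to the metric of $\Sigma\times\{-\delta\}$. Admissibility and \eqref{eq:crease} are open conditions, so Lemma~\ref{lem:glue} applies.
\end{proof}

\section{The weighted Jang equation}\label{sec:jang}

From now on $n\ge3$. We use the following form of the positive energy theorem.

\begin{theorem}[Brendle--Wang {\cite[Theorem~1.1]{BW}}]\label{thm:PET}
Let $(N,g)$ be a connected orientable Riemannian manifold of dimension $n+1\ge4$ without boundary. Assume that the complement of a compact subset is diffeomorphic to the complement of a ball in $\bbR^{n+1}$, and that there
\[
g=(1+\alpha|x|^{1-n})\,g_{\mathrm{eucl}}+O_\infty(|x|^{1-n-\delta})
\]
for some $\alpha\in\bbR$ and $\delta>0$. Let $k$ be a compactly supported symmetric $2$-tensor such that $(g,k)$ satisfies the strict dominant energy condition. Then $\alpha>0$.
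\end{theorem}

The next result is a weighted substitute for the Liu--Yau inequality \cite{LY}. The regularised Jang equation and the scalar curvature identity go back to Schoen--Yau \cite{SY}, and the boundary computation goes back to \cite{LY}. The idea of shielding the regularised graph instead of passing to a limit comes from \cite{BW}, which builds on \cite{LUY}.

\begin{proposition}\label{prop:LY}
Let $(\theta_+,\theta_-)$ be a fillable pair of positive functions on the sphere $\{|x|=r\}\subset\bbR^{n+1}$. Let $u_0>0$ be a smooth function on $\{|x|\ge r\}$ with $\Delta u_0<0$ and $u_0=1-A_0|x|^{1-n}+O_\infty(|x|^{-n})$. If
\begin{equation}\label{eq:LY}
\frac nr+\frac{2\,\partial_ru_0}{u_0}<\sqrt{\theta_+\theta_-}\qquad\text{on }\{|x|=r\},
\end{equation}
then $A_0<0$.
\end{proposition}

\begin{proof}
Let $N$ be a connected filling. After lowering $\theta_\pm$ slightly, Corollary~\ref{cor:lower} lets us assume that $X$ and $\psi$ vanish near $\partial N$. Then $H>|P|$ on $\partial N$.

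We may also assume that $N$ is orientable. Otherwise, pass to the orientation cover and cap off one of its two boundary spheres. As the cap, take a ball with a product collar and $k=\frac{c_1}ng$. It is admissible for large $c_1$ and has boundary expansions $\pm c_1$. Lemma~\ref{lem:glue} applies with a large constant $b$.

\medskip
\emph{Step 1: The equation.} Equip $N\times\bbR$ with $g+dy^2$ and $\hat k=k+\psi\,dy^2$. Let $\Gamma$ be the graph of a function $f$, with upward unit normal $\nu$ and second fundamental form $A_\Gamma$. Put
\[
w=\langle\nu,\partial_y\rangle>0,\qquad x=\langle X,\nu\rangle,\qquad\chi=A_\Gamma+\hat k|_{T\Gamma},\qquad\Theta=\tr\chi+x .
\]
Let $S$ and $X^\top$ be the tangential parts of $\hat k(\nu,\cdot)$ and $X$. For $\tau>0$ we solve
\begin{equation}\label{eq:jang}
\Theta=-\tau f\quad\text{in }N,\qquad f=0\quad\text{on }\partial N .
\end{equation}

We use the continuity method, multiplying $(\hat k,X)$ by a parameter in $[0,1]$. For the parameter $0$ we have the solution $f=0$. The linearisation is invertible because $\tau>0$. By \cite[Chapter~13]{GT}, it suffices to bound $f$ and $\nabla f$.

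At an interior maximum or minimum of $f$, equation \eqref{eq:jang} gives $|\tau f|\le C_1:=\max|\tr k|$.

Let $d$ be the distance to $\partial N$. Since $H>|P|$, there is $d_0>0$ such that for all large $L$ the graphs of $\pm Ld$ satisfy $\pm\Theta>0$ on $\{d\le d_0\}$. If also $Ld_0\ge C_1/\tau$, the comparison principle gives $|f|\le Ld$ there. This bounds $\nabla f$ on $\partial N$.

Let $\Theta'$ be the variation of $\Theta$ in the direction $w\nu$. Vertical translations preserve $\Theta$, and $\partial_y=w\nu+\partial_y^\top$. Hence
\begin{equation}\label{eq:transl}
\Theta'=-\partial_y^\top(\Theta)=\tau(1-w^2)\ge0 .
\end{equation}
On the other hand,
\[
\Theta'=-\Delta_\Gamma w+\langle2S-X^\top,\nabla w\rangle-|A_\Gamma|^2w+O(1)\,w,
\]
where $O(1)$ is bounded in terms of the data on $N$. At an interior minimum of $w$ we get $\tau(1-w^2)\le Cw$. This bounds $\nabla f$, and so \eqref{eq:jang} has a smooth solution.

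\medskip
\emph{Step 2: The scalar curvature of the graph.} Let $T=\tr\hat k$, and let $\mu_0,J_0$ be the usual energy and momentum densities of $(g+dy^2,\hat k)$. The variation formula for a null expansion \cite{AMS} and the identity $\nu'=-\nabla w$ give
\begin{align*}
\frac{(\tr\chi)'}{w}&=-\dv_\Gamma(\nabla\log w-S)-|\nabla\log w-S|^2+\tfrac12\scal_\Gamma\\
&\qquad-\mu_0-J_0(\nu)-\tfrac12|\chi|^2+T\tr\chi-\tfrac12(\tr\chi)^2,\\
\frac{x'}{w}&=\dv X-\dv_\Gamma X^\top-x\tr A_\Gamma-\langle X^\top,\nabla\log w\rangle .
\end{align*}
Put $Z=\nabla\log w-S+X^\top$, and let $v$ be the component of $\nu$ tangent to $N$. We add the two formulas and substitute
\[
\tr\chi=\Theta-x,\qquad\tr A_\Gamma=\Theta-x-T+\hat k(\nu,\nu),\qquad\hat k(X,\nu)=\langle S,X^\top\rangle+x\,\hat k(\nu,\nu).
\]
The result is
\[
\scal_\Gamma-2\dv_\Gamma Z-|Z|^2=\frac{2\Theta'}w+2\mu+2J(v)+|\chi|^2+|Z-X^\top|^2+\Theta^2-2\Theta T .
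\]
Let $\eps_0>0$ be the minimum of $\calE$. By \eqref{eq:transl} and the inequality $|\chi|^2\ge(\Theta-x)^2/(n+1)$, the right-hand side is at least $2\eps_0-C_0|\tau f|$, with $C_0$ independent of $\tau$.

Choose a smooth function $\varphi$ that vanishes near $0$ and satisfies $\varphi(y)^2\ge C_0|y|-\eps_0$ for $|y|\le C_1$. Put $\Phi=\varphi(\tau f)$. Since $|df|\le1$ in the metric of $\Gamma$, we can fix $\tau$ so small that $2|\nabla\Phi|<\eps_0$. Then $\Phi$ vanishes near $\partial\Gamma$, and
\begin{equation}\label{eq:shield}
\scal-2\dv Z-|Z|^2+\Phi^2-2|\nabla\Phi|>0\quad\text{on }\Gamma .
\end{equation}

\medskip
\emph{Step 3: The boundary of the graph.} We have $\partial\Gamma=\partial N\times\{0\}$. Let $\mathbf n$ be the exterior normal of $N$, and write $\nu=\cos\vartheta\,\partial_y+\sin\vartheta\,\mathbf n$. The exterior conormal of $\Gamma$ is $\eta=\cos\vartheta\,\mathbf n-\sin\vartheta\,\partial_y$, and the mean curvature of $\partial\Gamma$ in $\Gamma$ is $H\cos\vartheta$. With $\lambda=k(\mathbf n,\mathbf n)$, the equation $\Theta=0$ reads
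\[
A_\Gamma(\eta,\eta)+H\sin\vartheta+P+\lambda\cos^2\vartheta=0 .
\]
Moreover, $\partial_\eta w=-\sin\vartheta\,A_\Gamma(\eta,\eta)$ and $\langle S,\eta\rangle=\lambda\sin\vartheta\cos\vartheta$. Therefore $\langle Z,\eta\rangle=\tan\vartheta\,(H\sin\vartheta+P)$, and
\[
H\cos\vartheta+\langle Z,\eta\rangle=\frac{H+P\sin\vartheta}{\cos\vartheta}\ge\sqrt{H^2-P^2}=\sqrt{\theta_+\theta_-}.
\]

On the Euclidean region $\{|x|\ge r\}$ put $Z=2\nabla\log u_0$ and $\Phi=0$. Then \eqref{eq:shield} holds there too, because $2\dv Z+|Z|^2=4\Delta u_0/u_0<0$. By \eqref{eq:LY}, Lemma~\ref{lem:glue} applies to collars of the two boundaries, with $X=Z$, $k=0$, $\psi=0$ and $b=0$. We obtain a manifold $(\tilde N,\tilde g)$, Euclidean near infinity, on which \eqref{eq:shield} holds everywhere.

\medskip
\emph{Step 4: Removing the weight.} Put $\mathcal V=2\dv Z+|Z|^2=O_\infty(|x|^{-n-2})$. If $\phi$ is compactly supported and Lipschitz, or if $\phi=O_\infty(|x|^{1-n})$, then
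\[
\int_{\tilde N}4|\nabla\phi|^2+\mathcal V\phi^2=\int_{\tilde N}|2\nabla\phi-\phi Z|^2 .
\]
This vanishes only for $\phi=0$. Indeed, a solution of $2\nabla\phi=\phi Z$ is a multiple of $u_0$ near infinity, and if it vanishes at one point it vanishes identically.

By the Fredholm alternative, the equation $4\Delta u=\mathcal Vu$ therefore has a solution
\[
u=1-A|x|^{1-n}+O_\infty(|x|^{1/2-n}).
\]
Testing with the negative part of $u$ and applying the strong maximum principle shows that $u>0$. Integration by parts gives
\[
0\le\int_{\tilde N}|2\nabla u-uZ|^2=\lim_{R\to\infty}\int_{|x|=R}\big(4u\,\partial_ru-2u^2\langle Z,\partial_r\rangle\big)=4(n-1)|S^n|\,(A-A_0).
\]

Put $h=2\log u$, so that $2\Delta h+|\nabla h|^2=\mathcal V$. Define $g'=e^{2h/n}\tilde g$ and $k'=\frac1n\Phi\,e^{h/n}\tilde g$. Their energy and momentum densities satisfy
\begin{align*}
2e^{2h/n}(\mu'-|J'|)&=\scal_{\tilde g}-2\Delta h-\tfrac{n-1}n|\nabla h|^2+\tfrac{n+1}n\Phi^2-2\big|\nabla\Phi-\tfrac1n\Phi\nabla h\big|\\
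&\ge\scal_{\tilde g}-\mathcal V+\Phi^2-2|\nabla\Phi|+\tfrac1n\big(|\nabla h|-|\Phi|\big)^2>0 .
\end{align*}
Theorem~\ref{thm:PET} applies with $\alpha=-4A/n$. Hence $A_0\le A<0$.
\end{proof}

\section{Null collars and surgery}\label{sec:null}

In this section we prove Theorem~\ref{thm:boundary}. The function $\theta_-$ may be very negative in places. We therefore transport it along almost null collars, on which it obeys a linear equation.

\begin{lemma}\label{lem:null}
Let $\gamma_t$, $t\in[t_0,t_1]$, be a smooth path of metrics on a closed manifold $\Sigma$, and put $h=\frac12\tr_{\gamma_t}\dot\gamma_t$. Let $\lambda_0\in\bbR$ and $q\in C^\infty(\Sigma\times[t_0,t_1])$. Suppose that
\begin{align*}
x_+&=2\lambda_0h-2\partial_th-\tfrac12|\dot\gamma_t|^2,\\
x_-&=\tfrac12\scal_{\gamma_t}-\partial_tq-(\lambda_0+h)q,\\
\omega&=\tfrac12\dv_{\gamma_t}\dot\gamma_t-dh
\end{align*}
satisfy $(x_+,x_-,\omega)\in\mathcal C$ everywhere. Suppose also that some fillable pair on $(\Sigma,\gamma_{t_0})$ satisfies $L\theta_+>2h$ and $\theta_-/L>q$ at $t_0$, for a constant $L>0$. Then every pair on $(\Sigma,\gamma_{t_1})$ with $\theta_+<2h$ and $\theta_-<q$ at $t_1$ is fillable.
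\end{lemma}

\begin{proof}
On $\Sigma\times[t_0,t_1]$ take $g=\eps^2dt^2+\gamma_t$, so that $A=\dot\gamma_t/(2\eps)$. Set
\[
K=A-\frac{\eps q}n\gamma_t,\qquad\lambda=\frac{\lambda_0}\eps,\qquad\beta=0,\qquad X=0,\qquad\psi=0 .
\]
The expansions of the slices are $2h/\eps-\eps q$ and $\eps q$. Apply \eqref{eq:constraints} and \eqref{eq:remainders} with the unit normal $\nu=\eps^{-1}\partial_t$. As $\eps\to0$,
\[
\big(\eps^2(\mu+J(\nu)),\ \mu-J(\nu),\ \eps J|_{T\Sigma}\big)\longrightarrow(x_+,x_-,\omega)
\]
uniformly. So the collar is admissible for small $\eps$. Attach it by Lemma~\ref{lem:glue} with $e^b=L/\eps$. Then apply Corollary~\ref{cor:lower} with $e^b=\eps$ at the other end.
\end{proof}

\begin{proposition}\label{prop:sphere}
Theorem~\ref{thm:boundary} holds if $M$ is diffeomorphic to $S^n$.
\end{proposition}

\begin{proof}
Identify $M$ with $S^n$. In this proof, constants depend only on $g_M$. Let $(\theta_+,\theta_-)$ be fillable with $\theta_+\ge1$.

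Choose $\rho$ with $\rho^2\gamma_\circ>g_M$, and let $\gamma_t$, $t\in[0,1]$, be the linear path from $g_M$ to $\rho^2\gamma_\circ$. Then $h>0$. Fix constants $\lambda_0$, $C_1$ and $L$ such that
\[
x_+\ge1,\qquad\tfrac12\scal_{\gamma_t}+C_1>|\omega|^2,\qquad L>2\max h .
\]
Let $q$ solve
\[
\partial_tq+(\lambda_0+h)q=-C_1,\qquad q(0)=\theta_-/L-1 .
\]
By Lemma~\ref{lem:null}, the pair $(h(1),\,q(1)-1)$ is fillable on $(S^n,\rho^2\gamma_\circ)$. Since $\partial_t\dvol_{\gamma_t}=h\dvol_{\gamma_t}$, we have
\[
\int q(1)\dvol_{\gamma_1}=\frac{e^{-\lambda_0}}L\int_M\theta_--\mathrm{const}.
\]

Fix a constant $L'$ with $L'h(1)>2n/\rho$, and define $m\in C^\infty(S^n)$ by
\[
\frac n{2\rho}+\frac m{\rho^n}=\frac{q(1)-1}{L'}-1 .
\]
The mean value $\bar m$ of $m$ equals $C_2\int_M\theta_--C_3$ for constants $C_2>0$ and $C_3$. It therefore suffices to show that $\bar m\le0$.

Consider the path $t^2\gamma_\circ$, $t\in[\rho,r]$. For small $\lambda_0=\eta>0$, let $q_\eta$ solve
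\[
\partial_tq_\eta+\Big(\eta+\frac nt\Big)q_\eta=\frac{n(n-1)}{2t^2}-\eta,\qquad q_\eta(\rho)=\frac n{2\rho}+\frac m{\rho^n}.
\]
Then $(x_+,x_-,\omega)=(2n\eta/t,\,\eta,\,0)\in\mathcal C$, and $q_\eta\to\frac n{2t}+\frac m{t^n}$ as $\eta\to0$. By Lemma~\ref{lem:null}, the round sphere of any radius $r>\rho$ carries fillable pairs arbitrarily close to
\[
\Big(\frac{2n}r,\ \frac n{2r}+\frac m{r^n}\Big).
\]
For large $r$ both functions are positive, and their geometric mean is $\frac nr+\frac m{r^n}+O(r^{1-2n})$.

Suppose that $\bar m>0$. Let $v_0$ be the decaying harmonic function on $\{|x|\ge1\}$ with $2\partial_rv_0=m-\bar m/2$ on the unit sphere. Then
\[
v_0=-A_0|x|^{1-n}+O_\infty(|x|^{-n}),\qquad A_0=\frac{\bar m}{4(n-1)}>0 .
\]
For small $\eps>0$, the function $v=v_0-\eps|x|^{-n}$ satisfies $\Delta v<0$, and $2\partial_rv<m$ on the unit sphere. Put $u_0(x)=1+r^{1-n}v(x/r)$. For large $r$ this function is positive and satisfies \eqref{eq:LY}. This contradicts Proposition~\ref{prop:LY}.
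\end{proof}

The reduction to spheres by means of a fixed null-bordism follows the strategy of \cite{FHH}; compare also \cite{Mi2}. We use a single surgery. It is preceded by a boost of variable angle, which plays the role of the partition of unity in \cite{Ba1}.

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
We may assume that $M$ bounds. Fix a compact Riemannian manifold $(B,g_B)$ with boundary $M$ and a product collar $M\times[0,1]$. Choose finitely many smooth functions $\phi_j$ with $\sum_j\phi_j^2=1$, each supported in an open coordinate disc. It suffices to bound $\int_M\phi^2\theta_-$ for $\phi=\phi_j$.

Let $\chi\ge0$ be a cutoff function supported in the same disc and equal to $1$ on $\supp\phi$. Choose a smooth closed ball $U\subset M\times[0,1)\subset B$ whose boundary contains a neighbourhood of $\supp\chi$ in $M\times\{0\}$. For example, take a convex body with a flat face in coordinates. Let $H_U$ be the mean curvature of $\partial U$ for the normal pointing into $U$. Fix a constant $c_1$ with
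\[
c_1>2\max|d\phi|,\qquad c_1\ge1+\max|H_U|,\qquad\scal_{g_B}+\tfrac{n+1}nc_1^2>0 .
\]
Then $B$ is admissible for $k=\frac{c_1}ng_B$, $X=0$, $\psi=0$. None of these choices depends on $\theta_\pm$.

Let $(\theta_+,\theta_-)$ be fillable with $\theta_+\ge1$, and put
\[
\theta'_+=c_1,\qquad\theta'_-=\frac{\phi^2\theta_-}{4c_1}-c_1,\qquad F=\phi^2+\eps,\qquad e^b=\frac{4c_1}F .
\]
For small $\eps>0$ we have $F\le2$ and
\[
e^b\theta_+-\theta'_+\ge\frac{2c_1}F,\qquad e^{-b}\theta_--\theta'_-=\frac{\eps\theta_-}{4c_1}+c_1\ge\frac{c_1}2,\qquad|db|^2\le\frac{4|d\phi|^2}F<\frac{c_1^2}F .
\]
So Corollary~\ref{cor:lower} applies.

Take $\Lambda$ to be a large multiple of $\chi$. Then \eqref{eq:germ} is admissible along $t=0$: on $\supp\phi$ because $\Lambda$ is large, and elsewhere by the choice of $c_1$. We obtain a filling $N_0$ which, near the boundary and away from $\supp\chi$, has the product metric and $k=\frac{c_1}ng$. Consequently
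\[
N=(N_0\cup_MB)\setminus\operatorname{int}U
\]
is a smooth admissible weighted data set. Its boundary is the sphere $\partial U$, with a metric independent of $\theta_\pm$. Along $\partial U$ we have $\beta=0$, and the expansions are
\[
H_U+c_1\ge1\qquad\text{and}\qquad H_U-c_1+\frac{\phi^2\theta_-}{4c_1},
\]
where the last term is extended by zero. Proposition~\ref{prop:sphere} now bounds $\int_M\phi^2\theta_-$.
\end{proof}

\appendix
\section{Examples of large total mean curvature}\label{app}

Recall that if $\Delta u=0$ and $u>0$, the metric $u^{4/(n-1)}g$ has positive scalar curvature whenever $g$ does. On a boundary component where $u=1$, its mean curvature is $H+\frac{2n}{n-1}\partial_\nu u$. We use Lemma~\ref{lem:glue} with $k$, $X$, $\psi$ and $b$ all zero. In this case it smooths strictly mean convex corners within positive scalar curvature, and its proof is valid for all $n\ge2$.

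B\"ar's examples \cite{Ba2} use a scalar-flat cylinder whose two ends have mean curvature of opposite signs. The construction below concentrates the negative part near a single point.

\begin{proof}[Proof of (B)]
Let $\eps>0$. We construct a fill-in with $\scal>0$, $\|H_-\|_q<\eps$ and $\int_MH>1/\eps$.

\medskip
\emph{Step 1: Large mean curvature with an extra boundary sphere.} By \cite[Theorem~1.1]{SWW}, every metric on the boundary of a compact manifold extends to a metric of positive scalar curvature. So there is a connected fill-in $(\Omega_0,g_0)$ with $\scal_{g_0}>0$. Let $H_0$ be its mean curvature.

Choose a finite disjoint union $E\subset M$ of closed discs whose complement has small volume. For small $\ell$, choose a smooth closed ball $U$ in the interior of $\Omega_0$ with $U\cap(E\times[0,\ell])=E\times\{\ell\}$ in Fermi coordinates. To get one, thicken the discs $E\times\{\ell\}$ and join them by tubes.

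On $\Omega_1=\Omega_0\setminus\operatorname{int}U$, let $u$ be harmonic with $u=1$ on $M$ and $u=\frac12$ on $S:=\partial U$. The metric $g_1=u^{4/(n-1)}g_0$ has positive scalar curvature and induces $g_M$. Its mean curvature on $M$ satisfies $H_1\ge H_0$.

A bounded harmonic function on a flat slab with constant values on both faces is affine. Rescaling by $1/\ell$ therefore shows that $\ell\,\partial_\nu u\to\frac12$ as $\ell\to0$, locally uniformly in the interior of $E$. Hence we can fix $E$ and then $\ell$ so that
\[
\|(H_1)_-\|_q<\eps,\qquad\int_MH_1>1/\eps .
\]
Let $\gamma_S$ and $H_S$ be the metric and the exterior mean curvature of $S$ in $(\Omega_1,g_1)$.

\medskip
\emph{Step 2: A collar.} This is the collar construction of \cite{SWW}. Identify $S$ with $S^n$ and choose $\rho$ with $\rho^2\gamma_\circ<\gamma_S$. For $\gamma'$ close to $\rho^2\gamma_\circ$ in $C^\infty$, let $\gamma_t$, $t\in[0,1]$, be the linear path from $\gamma'$ to $\gamma_S$. Then $h=\frac12\tr\dot\gamma_t>0$. The metric $\delta^2e^{2Lt}dt^2+\gamma_t$ has scalar curvature
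\[
\scal_{\gamma_t}+\delta^{-2}e^{-2Lt}\big(2Lh-2\partial_th-h^2-\tfrac14|\dot\gamma_t|^2\big),
\]
and its slices have mean curvature $\delta^{-1}e^{-Lt}h$.

Fix $L$ large and then $\delta$ small, uniformly in $\gamma'$. Then the collar has positive scalar curvature, and the slice $t=1$ has mean curvature greater than $1-H_S$. The slice $t=0$ has mean curvature less than some constant $K_0$ independent of $\gamma'$.

\medskip
\emph{Step 3: An end of negative mass.} Let $x_r\in\Omega_1$ be the point at distance $r$ from a fixed point of $M$ along the interior normal. Let $G_r$ be the Dirichlet Green's function of $(\Omega_1,g_1)$ with pole $x_r$, normalised by $G_r\sim d(\cdot,x_r)^{1-n}$. For $K>0$ put
\[
g_r=\big(1+Kr^{(n-1)/2}G_r\big)^{4/(n-1)}g_1\quad\text{on }\Omega_1\setminus\{x_r\}.
\]
This metric has positive scalar curvature and the same boundary metric as $g_1$. We use the standard Poisson kernel estimate $|\partial_\nu G_r|\le Cr\,d(\cdot,x_r)^{-n-1}$. It shows that, as $r\to0$, the mean curvature $H_r$ of $g_r$ converges uniformly to $H_S$ on $S$. On $M$ it gives
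\begin{equation}\label{eq:critical}
\|H_r-H_1\|_q\le CK\,r^{\frac nq-\frac{n+1}2}\longrightarrow0,
\end{equation}
because $q<p$.

Rescale Fermi coordinates by $1/r$. Then $r^{n-1}G_r$ converges, smoothly away from the pole, to the Green's function $G_\infty$ of a Euclidean half-space. Hence $g_r$ converges smoothly on compact subsets of the punctured open half-space to $(KG_\infty)^{4/(n-1)}g_{\mathrm{eucl}}$.

Apply a M\"obius transformation that takes the half-space to $\{|x|>1\}$ and the pole to infinity. It turns the limit metric into a constant multiple of $(1-|x|^{1-n})^{4/(n-1)}g_{\mathrm{eucl}}$. So the limit is a Schwarzschild metric of mass $-c_nK^2$ with $c_n>0$. In it, the centred sphere with metric $\rho^2\gamma_\circ$ has mean curvature
\[
\frac n\rho\sqrt{1+2c_nK^2\rho^{1-n}}
\]
for the normal pointing towards the pole. Fix $K$ so that this exceeds $K_0$.

For small $r$, the pole $x_r$ is then enclosed by a sphere $S_r$ whose metric $\gamma'$ is close to $\rho^2\gamma_\circ$ and whose mean curvature exceeds $K_0$. Remove the ball bounded by $S_r$, and join $S_r$ to $S$ by the collar of Step~2. Both corners satisfy \eqref{eq:crease}. After smoothing them we obtain a fill-in of $(M,g_M)$ with positive scalar curvature and mean curvature $H_r$. By \eqref{eq:critical} and Step~1, it has the required properties for small $r$.
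\end{proof}

For the round sphere, (C) is shown in \cite{Ba1} using hyperbolic balls. The general case is just as simple.

\begin{proof}[Proof of (C)]
Let $\chi\colon[0,\infty)\to[0,1]$ be smooth, equal to $0$ near $0$ and equal to $1$ on $[1,\infty)$. Let $y''=\chi y$ with $y=1$ near $0$. Then $y'/y\to1$, so we can fix $T$ with $y'(T)/y(T)>1-\eps$.

Take a fixed fill-in with a product collar and multiply its metric by $y(T)^{-4/(n+1)}$. For $b>0$, attach $M\times[0,T/b]$ with the metric
\[
dt^2+\big(y(bt)/y(T)\big)^{4/(n+1)}g_M .
\]
The result is a smooth fill-in of $(M,g_M)$ with
\[
\scal\ge-C(T)-\frac{4n}{n+1}b^2,\qquad H=\frac{2n}{n+1}\,b\,\frac{y'(T)}{y(T)},
\]
where $C(T)$ does not depend on $b$. For large $c$, choose $b$ with $C(T)+\frac{4n}{n+1}b^2=\frac{n+1}nc^2$. Then $H/c\to y'(T)/y(T)$ as $c\to\infty$.
\end{proof}

\end{document}
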